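\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defintro}{Definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\D}[1]{\ensuremath{(\mathcal D_{#1})}}
\DeclareMathOperator{\Pal}{Pal}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Dehn functions of Artin kernels and coabelian subgroups]{Dehn functions of Artin kernels and of coabelian subgroups of right-angled Artin groups}
\author{Claude}
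\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Dehn function of every finitely presented kernel of a non-zero homomorphism from a right-angled Artin group to $\Z$. It is a polynomial of degree at most four, and the degree can be read from the defining graph and the set of generators that are killed. This extends the classification for Bestvina--Brady groups due to Chang, Garc\'ia-Mej\'ia and Migliorini. We also show that such a kernel has a simply connected asymptotic cone exactly when its Dehn function is at most quadratic. For finitely presented kernels of maps to $\Z^r$ we prove a polynomial upper bound, and we realise a set of exponents that is dense in $[4,\infty)$. Non-integer and arbitrarily large exponents occur already for $r=2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_\Gamma$ be the right-angled Artin group on a finite simplicial graph $\Gamma$. A subgroup of $A_\Gamma$ is \emph{coabelian} if it contains the commutator subgroup, and its \emph{corank} is the torsion-free rank of the quotient. The kernel $K_\chi$ of a non-zero homomorphism $\chi\colon A_\Gamma\to\Z$ is called an \emph{Artin kernel}. When $\chi$ sends all generators to $1$, one obtains the Bestvina--Brady group $BB_\Gamma$ \cite{BB}. Meier, Meinert and VanWyk determined the finiteness properties of all coabelian subgroups \cite{MMV}. The quantitative counterpart of their theorem is the following problem.

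\begin{question}\label{q}
What are the Dehn functions of the finitely presented coabelian subgroups of right-angled Artin groups?
\end{question}

For Bestvina--Brady groups, Dison obtained a quartic upper bound \cite{Dison}, which was reproved geometrically in \cite{ABDDY}. Carter and Forester obtained a quadratic one for joins of three graphs \cite{CF}. Chang, Garc\'ia-Mej\'ia and Migliorini then settled this case: the Dehn function of $BB_\Gamma$ is $n^d$ with $d\in\{1,2,3,4\}$, and they computed $d$ from $\Gamma$ \cite[Theorem 1]{CGM}.

Much less is known for other coabelian subgroups. The general upper bound, due to Llosa Isenrich, is exponential \cite{LI}. Polynomial bounds and some exact values are known for several families inside direct products \cite{KL,ABILM1,ABILM2}, and general combination theorems for upper bounds appear in \cite{LW,SW}. Among arbitrary subgroups of right-angled Artin groups, Bridson found an exponential Dehn function \cite{Bridson}. Brady and Soroko realised every integer exponent and asked for other types of growth \cite{BS}. Dense sets of exponents are known for subgroups of CAT(0) groups \cite{BF}.

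We answer Question~\ref{q} completely in corank one. In higher corank we do not obtain a full classification. We prove that the Dehn function is always polynomially bounded, and that no finite list of exponents can exist from corank two onwards.

\subsection{Main results}

We identify the vertices of $\Gamma$ with the generators of $A_\Gamma$, so two vertices \emph{commute} if they are equal or adjacent. All subgraphs are induced. A non-empty graph is \emph{irreducible} if it is not a join of two non-empty subgraphs. Given $\chi\colon A_\Gamma\to\R$, a vertex $v$ is \emph{living} if $\chi(v)\neq0$ and \emph{dead} otherwise.

\begin{defintro}
The \emph{palette} $\Pal(P)$ of a subgraph $P$ is the subgraph spanned by the living vertices that commute with every vertex of $P$. A subgraph $C$ \emph{dominates} $P$ if each vertex of $P$ commutes with some vertex of $C$. A \emph{coloured join} is a pair $(P,Q)$ of disjoint irreducible subgraphs with non-empty palettes such that each vertex of $P$ is adjacent to each vertex of $Q$.
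\end{defintro}

\begin{defintro}
Suppose that $K_\chi$ is finitely presented. The pair $(\Gamma,\chi)$ always has property \D1. It has property
\begin{itemize}
\item[\D2] if $\Gamma$ is not a tree;
\item[\D3] if the palette of some irreducible subgraph has at least two components, or some coloured join $(P,Q)$ satisfies $\Pal(P)\cap\Pal(Q)=\emptyset$;
\item[\D4] if there is a coloured join $(P,Q)$ such that no component of $\Pal(P)$ dominates $Q$ and no component of $\Pal(Q)$ dominates $P$.
\end{itemize}
\end{defintro}

\begin{thmintro}\label{main}
Let $\chi\colon A_\Gamma\to\Z$ be non-zero with finitely presented kernel, and let $d$ be the largest $k\in\{1,2,3,4\}$ such that $(\Gamma,\chi)$ has \D k. Then
\[
\delta_{K_\chi}(n)\asymp n^{d}.
\]
\end{thmintro}

In particular, the Dehn function depends on $\chi$ only through its set of dead vertices. Note that \D4 implies \D3, since a vertex of $\Pal(P)\cap\Pal(Q)$ dominates both $P$ and $Q$. If no vertex is dead, the conditions reduce to those of \cite{CGM}; see Section~\ref{sec:examples}. Our proof does not use the main theorem of \cite{CGM}.

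The next two theorems describe what happens in higher corank.

\begin{thmintro}\label{poly}
Every finitely presented coabelian subgroup of a right-angled Artin group has polynomially bounded Dehn function.
\end{thmintro}

\begin{thmintro}\label{dense}
\leavevmode
\begin{enumerate}
\item Let $p\geq2$ and $k\geq1$ be integers such that $\beta=3-\log_p(2^{1/k}-1)$ exceeds $4$. Then $n^\beta$ is the Dehn function of a coabelian subgroup of a right-angled Artin group. These numbers $\beta$ are dense in $[4,\infty)$.
\item There is a graph $\Gamma$ with $21$ vertices such that, for a dense set of $\beta\in[8,\infty)$, some epimorphism $A_\Gamma\to\Z^2$ has finitely presented kernel with Dehn function $n^\beta$.
\end{enumerate}
\end{thmintro}

As far as we know, these are the first subgroups of right-angled Artin groups, normal or not, whose Dehn function is shown to be a non-integer power of $n$.

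\subsection{Applications of the main results}

In \cite{CGM} it is asked whether a Bestvina--Brady group with superquadratic Dehn function can have simply connected asymptotic cones. The answer is negative, for all Artin kernels.

\begin{corintro}\label{cones}
Let $K_\chi$ be finitely presented. If $(\Gamma,\chi)$ has \D3, then no asymptotic cone of $K_\chi$ is simply connected. Otherwise all of them are.
\end{corintro}

Bridson conjectured that finitely presented subgroups of direct products of free groups have polynomially bounded Dehn functions. The coabelian case is recorded as open in \cite{LI}. Theorem~\ref{poly} contains it.

\begin{corintro}
Bridson's conjecture holds for coabelian subgroups of direct products of finitely many finitely generated free groups.
\end{corintro}

\subsection{Examples}\label{sec:examples}

\emph{Bestvina--Brady groups.} Suppose that all vertices are living. If $P$ is irreducible and $a,b$ lie in different components of $\Pal(P)$, then $(P,\{a,b\})$ is a coloured join with disjoint palettes. So the first clause of \D3 implies the second.

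Let $(P,Q)$ be a coloured join with disjoint palettes, and let $\Lambda$ be a maximal reducible subgraph containing $P\cup Q$. Each of $P,Q$ lies in one irreducible factor of $\Lambda$. A factor containing neither of them, or consisting of one vertex, would lie in both palettes. Hence $\Lambda=\Lambda_1*\Lambda_2$ with $\Lambda_i$ irreducible, $|\Lambda_i|\geq2$, $P\subseteq\Lambda_1\subseteq\Pal(Q)$ and $Q\subseteq\Lambda_2\subseteq\Pal(P)$. If $(P,Q)$ witnesses \D4, then both factors are disconnected, which means that the flag complex of $\Lambda$ is not simply connected. Conversely, the two factors of a maximal reducible subgraph of this form are each other's palettes. They witness \D3, and also \D4 when both are disconnected. Thus Theorem~\ref{main} specialises to \cite[Theorem 1]{CGM}.

\emph{A dead square.} Let $k\in\{2,3,4\}$. Start with a square $P*Q$ of dead vertices. For each $k$-element set $I$ of its vertices add a living vertex adjacent to the members of $I$, and make all living vertices pairwise adjacent. The kernel is finitely presented by Theorem~\ref{mmv} below, and its Dehn function is $n^{6-k}$. Indeed, for $k=4$ the living vertex lies in every palette. For $k=2$ the pair $(P,Q)$ witnesses \D4, and for $k=3$ it witnesses \D3. For $k=3$ property \D4 fails: one member of any coloured join has at most two dead vertices, so its palette contains two living vertices, and these dominate $\Gamma$. In all three cases the Bestvina--Brady group of the living subgraph is abelian.

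\emph{A non-integer exponent.} The choice $p=k=2$ in Theorem~\ref{dense} gives a subgroup of corank $4$ with Dehn function $n^{\beta}$, where $\beta=3+\log_2(1+\sqrt2)\approx4.27$.

\subsection{Strategy of the proofs}

For the upper bounds in Theorem~\ref{main} we push fillings into a level set, as in \cite{Dison,ABDDY}. From \cite{CGM} we take the idea of colouring a path by a generator that commutes with it, and the reduction to bigons and commutators. The reduction there cuts along corridors, each coloured by its own label. A dead corridor provides no colour, so a different decomposition is needed. We use a greedy normal form that runs cyclically through the colours. Its pieces carry weights that bound the nearby heights and have linear sum, so we can afford one commutator for every pair of pieces.

For the lower bounds we count crossings of annuli, again following \cite{CGM}. With dead vertices there need not be a point avoiding all long annuli. We use instead a point at which long horizontal and long vertical annuli are equally numerous.

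Theorem~\ref{poly} rests on the endomorphisms that raise all generators to a power. Power maps and doubling were used for products of free groups in \cite{ABILM1}. We pass to a larger finitely presented kernel, on which every power map that we need is a composition of logarithmically many fixed endomorphisms.

For Theorem~\ref{dense} we build kernels whose word metric obeys a self-similar recursion, in the spirit of the snowflake groups of \cite{BrBr,BBFS}. We turn distortion into area by a centralising HNN extension, a standard device \cite[III.$\Gamma$.6]{BH}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:colour} introduces coloured paths and the normal form. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and lower bounds in Theorem~\ref{main}, and Corollary~\ref{cones}. Sections~\ref{sec:poly} and~\ref{sec:dense} prove Theorems~\ref{poly} and~\ref{dense}.

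\section{Preliminaries}\label{sec:prelim}

\subsection{Dehn functions}

We use the usual notions of van Kampen diagram, area and Dehn function \cite{BH}. We write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$, and $f\asymp g$ if also $g\preccurlyeq f$. Up to $\asymp$, the Dehn function is unchanged by passing to a subgroup of finite index. Constants in $O(\cdot)$ depend only on the groups and on choices that have been fixed, never on the paths or words being estimated.

\subsection{Finite presentability}

For a non-zero $\chi\colon A_\Gamma\to\R$, let $L$ be the flag complex on the living vertices. Consider the conditions:
\begin{itemize}
\item[(F1)] $L$ is connected and simply connected;
\item[(F2)] every vertex of $\Gamma$ has a non-empty connected palette;
\item[(F3)] every edge of $\Gamma$ has a non-empty palette.
\end{itemize}
The last two are automatic for living vertices and for edges with a living endpoint.

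\begin{theorem}[\cite{MMV}; see also \cite{BG}]\label{mmv}
The kernel of an epimorphism $\phi\colon A_\Gamma\to\Z^r$ is finitely presented if and only if $\lambda\circ\phi$ satisfies \textup{(F1)--(F3)} for every non-zero linear form $\lambda$ on $\R^r$.
\end{theorem}

\begin{lemma}\label{tree}
Let $K_\chi$ be a finitely presented Artin kernel. If $\Gamma$ is a tree, then $K_\chi$ is free. Otherwise $\delta_{K_\chi}(n)\succcurlyeq n^2$.
\end{lemma}

\begin{proof}
If $\Gamma$ contains a triangle, then $K_\chi$ contains $\Z^2$. It is then not hyperbolic, so its Dehn function is at least quadratic.

Suppose that there is no triangle. Then $L$ is a tree by (F1), no two dead vertices are adjacent by (F3), and each dead vertex has one neighbour by (F2). So $\Gamma$ is a tree whose dead vertices are leaves. The group $A_\Gamma$ is either $\Z$ or a tree of copies of $\Z^2$ amalgamated along living generators. In the latter case $K_\chi$ acts on the Bass--Serre tree with trivial edge stabilisers and infinite cyclic vertex stabilisers, so it is free.
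\end{proof}

\subsection{Hyperplanes}

Let $V$ be the vertex set of $\Gamma$, and let $X$ be the universal cover of the Salvetti complex. It is a CAT(0) cube complex with vertex set $A_\Gamma$. Paths and geodesics are combinatorial. We use the following standard facts; see for instance \cite{Wise}.

Each hyperplane has a label in $V$. Crossing hyperplanes have adjacent labels, and two edges at a vertex with adjacent labels span a square. If two vertices on the same side of a hyperplane $U$ are endpoints of edges dual to $U$, then every hyperplane separating them crosses $U$.

The set $\HH(x,y)$ of hyperplanes separating two vertices $x,y$ is partially ordered, with $U<W$ if $U$ separates $x$ from $W$. Two distinct members are comparable exactly when they do not cross. Geodesics from $x$ to $y$ correspond to linear extensions of this order.

For $a\in V$, let $\St(a)$ be the subgraph of vertices commuting with $a$. An \emph{$a$-star} is the convex subcomplex spanned by a coset $gA_{\St(a)}$. Every hyperplane labelled $a$ lies in an $a$-star. The \emph{gate} of a vertex $y$ in a convex subcomplex $Y$ is the vertex of $Y$ nearest to $y$. It lies on a geodesic from any vertex of $Y$ to $y$, and no hyperplane crossing $Y$ separates it from $y$.

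Finally, a null-homotopic word of length $n$ is reduced to the empty word by cancellations and at most $n^2$ commutations. So a loop of length $n$ has a filling of area at most $n^2$ within distance $n$ of its base point.

\section{Coloured paths}\label{sec:colour}

In Sections~\ref{sec:colour}--\ref{sec:lower}, $K=K_\chi$ is a finitely presented Artin kernel, so (F1)--(F3) hold. The \emph{height} $h\colon X\to\R$ is the extension of $\chi$ that is affine on cubes. Living vertices are also called \emph{colours}, and a hyperplane is \emph{living} if its label is.

\subsection{The pushdown}

Let $E\subseteq X\times L$ be the union of the cells $c\times\sigma$, where $c$ is a cube and $\sigma$ is a simplex whose vertices commute with all edge labels of $c$. Give a $2$-cell $c\times\sigma$ the \emph{cost} $(1+\max_c|h|)^{\dim\sigma}$. The cost of a loop in $E$ is the least total cost of a van Kampen diagram for it. The cost of replacing one path by another with the same endpoints is the cost of the loop they form.

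Fix a colour $o$ and, for each colour $a$, a path $\tau_a$ in $L$ from $o$ to $a$. Let $p$ be a path in $X$ from $x$ to $y$. Its \emph{support} is the subgraph spanned by its labels, and $\Pal(p)$ is the palette of its support. For $a\in\Pal(p)$, the \emph{coloured path}
\[
[p]_a=(\{x\}\times\tau_a)\,(p\times\{a\})\,(\{y\}\times\tau_a)^{-1}
\]
runs in $E$ from $(x,o)$ to $(y,o)$. Up to backtracking, $[pq]_a=[p]_a[q]_a$. Fix a preferred colour in each non-empty palette, and write $[p]$ when this colour is used. Then $[p^{-1}]=[p]^{-1}$, and $[e]$ is defined for every edge $e$ by (F2).

Fix a finite presentation of $K$, and spell each generator by a word in $V^{\pm1}$. A null-homotopic word $w$ in the generators of $K$ then gives a loop $e_1\cdots e_n$ in $X$ with $n=O(|w|)$. On this loop $|h|\leq R$, for a constant $R$.

\begin{lemma}\label{push}
If the loop $[e_1]\cdots[e_n]$ has cost $c$, then $\Area_K(w)=O(c+n)$.
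\end{lemma}

\begin{proof}
For a cell of $E$, the labels of the cube and the vertices of the simplex commute pairwise. So the cube lies in a unique flat of $X$ with these directions. Let $\mathbf e_a$ be the unit vector of this flat in direction $a$, and put
\[
\Pi\Big(x,\sum_a t_a a\Big)=x-h(x)\sum_a \frac{t_a}{\chi(a)}\,\mathbf e_a .
\]
These formulae agree on faces and define a map $\Pi\colon E\to h^{-1}(0)$. On each cell, $\Pi$ is $O(1)$-Lipschitz in $x$ and $O(|h(x)|)$-Lipschitz in $t$. The distance from $\Pi(x,t)$ to $x$ is $O(|h(x)|)$.

Divide each edge $\{x\}\times\sigma$ into $1+|h(x)|$ equal segments. This extends to a triangulation of each $2$-cell whose triangles have $\Pi$-images of bounded diameter and whose size is at most a constant times the cost of the cell. Use a diagonal if $\dim\sigma=0$, a ladder between the two subdivided sides if $\dim\sigma=1$, and the regular subdivision if $\dim\sigma=2$.

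Subdivide a diagram of cost $c$ in this way, and send each vertex to an element of $K$ nearest to its $\Pi$-image. The action of $K$ on $h^{-1}(0)$ is proper and cocompact. So adjacent vertices go to elements at bounded distance in $K$, and each of the $O(c)$ triangles has bounded area in $K$. The new boundary has $O(n)$ vertices and follows $w$ at bounded distance, because $|h|\leq R$ there. Joining it to $w$ adds area $O(n)$.
\end{proof}

\subsection{A normal form}

List the colours as $a_1,\dots,a_m$ and extend the list periodically. Given vertices $x,y$, put $x_0=x$ and let $x_i$ be the gate of $y$ in the $a_i$-star containing $x_{i-1}$. Choose a geodesic $p_i$ from $x_{i-1}$ to $x_i$. Every generator commutes with a colour, so the distance to $y$ drops at least once in every $m$ steps until $y$ is reached. Thus $p_1p_2\cdots$ is a geodesic from $x$ to $y$. We call it the \emph{normal form}, and we call the non-trivial $p_i$ its \emph{pieces}. Let $\nu(x,y)$ be the product of the coloured pieces $[p_i]$.

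\begin{lemma}\label{overlap}
Let $a$ be a colour and $Y$ an $a$-star. In any normal form, at most $(|V|+1)(m+1)$ pieces cross a hyperplane that crosses $Y$.
\end{lemma}

\begin{proof}
Write $\HH(x,y)=\cS^-\sqcup\cS\sqcup\cS^+$. Here the members of $\cS$ cross $Y$, those of $\cS^-$ separate $x$ from $Y$, and those of $\cS^+$ separate $Y$ from $y$. The set $\cS^-$ is closed downwards and $\cS^+$ is closed upwards. Let $t(U)$ be the index $i$ such that $p_i$ crosses $U$; this function is monotone. For each label $s$ occurring in $\cS^-$, let $r_s$ be the largest value of $t$ on the members of $\cS^-$ labelled $s$.

Let $W\in\cS$. Let $r$ be the largest value of $t$ on $\{U\in\cS^-:U<W\}$, with $r=0$ if this set is empty. It suffices to show that $r$ is $0$ or one of the $r_s$, and that $r\leq t(W)\leq r+m$.

If the set is non-empty, choose a maximal element $U$ of it with $t(U)=r$, and let $s$ be its label. Choose $W'\leq W$ covering $U$ in the order. Then $W'\in\cS$. Some geodesic crosses $U$ and $W'$ consecutively, and they do not cross, so their labels are not adjacent. Hence every $U'\in\cS^-$ labelled $s$ is comparable with $W'$. Since $\cS^-$ is closed downwards, $U'<W'\leq W$. Therefore $r=r_s$.

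Clearly $r\leq t(W)$. Choose $i$ with $r<i\leq r+m$ and $a_i=a$, and suppose that $t(W)\geq i$. The hyperplanes $U\leq W$ with $t(U)\geq i$ form a downward closed subset of $\HH(x_{i-1},y)$, and they all lie in $\cS$. So some path from $x_{i-1}$ with labels in $\St(a)$ crosses $W$. Thus $W$ crosses the $a$-star of $x_{i-1}$ and does not separate $x_i$ from $y$. This gives $t(W)=i\leq r+m$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $d$ be as in Theorem~\ref{main}. In this section we assume $d\geq2$ and prove the following.

\begin{theorem}\label{upper}
We have $\delta_K(n)\preccurlyeq n^d$.
\end{theorem}

\subsection{Bigons and rectangles}

The next two lemmas adapt the estimates of \cite[Section 5.1]{CGM} to palettes of living vertices.

\begin{lemma}\label{bigon}
Let $p$ be a non-trivial path on which $1+|h|\leq H$, and let $a,b\in\Pal(p)$. The cost of replacing $[p]_a$ by $[p]_b$ is
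\begin{enumerate}
\item $O((|p|+H)H)$ if $a$ and $b$ lie in the same component of $\Pal(p)$;
\item $O(|p|H^2)$ in general.
\end{enumerate}
In particular, it is $O((|p|+H)H^{d-1})$ if $p$ has irreducible support.
\end{lemma}

\begin{proof}
For (1), join $a$ to $b$ by a path $\rho$ in $\Pal(p)$ of length less than $|V|$. The strip $p\times\rho$ lies in $E$ and costs $O(|p|H)$. Over each endpoint of $p$ there remains the loop $\tau_a\rho\tau_b^{-1}$. It has bounded area in $L$ by (F1), so it costs $O(H^2)$. For (2), apply (1) to each edge of $p$, using (F2). The last claim follows from (2) if $d\geq3$. If $d=2$, it follows from (1) and the failure of \D3.
\end{proof}

\begin{lemma}\label{rectangle}
Let $pq$ be a path such that the supports of $p$ and $q$ form a coloured join. Let $q'p'$ be the other two sides of the rectangle that they span, and suppose that $1+|h|\leq H$ on this rectangle. Then replacing $[p][q]$ by $[q'][p']$ costs
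\[
O\big((|p|+H)(|q|+H)H^{d-2}\big).
\]
\end{lemma}

\begin{proof}
If $d=2$, the two palettes are connected and share a colour $a$. Recolour the four sides with $a$ by Lemma~\ref{bigon}(1). Then fill with $|p||q|$ squares of cost $1$.

If $d=3$, we may assume by symmetry that a component $C$ of $\Pal(q)$ dominates the support of $p$. Cut the rectangle into strips $e\times q$, one for each edge $e$ of $p$. Give all $|p|+1$ copies of $q$ a fixed colour in $C$. For the two outer copies this costs $O(|q|H^2)$. For each strip, choose $a\in C$ commuting with the label of $e$. Recolouring the four sides of the strip with $a$ costs $O((|q|+H)H)$, after which it is filled by $|q|$ squares of cost $1$. The total is $O(|p|(|q|+H)H+|q|H^2)$.

If $d=4$, colour the interior edges arbitrarily. By (F3), the four edges of each square can be given a common colour, at cost $O(H^2)$. The total is $O(|p||q|H^2)$.
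\end{proof}

\subsection{Filling triangles}

\begin{proposition}\label{triangle}
Let $\gamma$ be a path of length $n\geq1$ on which $|h|\leq R$, and let $x,y,z$ be vertices of $\gamma$. Then the loop $\nu(x,y)\nu(y,z)\nu(x,z)^{-1}$ costs $O(n^d)$.
\end{proposition}

\begin{proof}
Let $\HH$ be the set of hyperplanes crossed by $\gamma$, so $|\HH|\leq n$. The three normal forms make up a geodesic triangle in $X$, which crosses only members of $\HH$.

\emph{Step 1: weights.} For a piece $p$ of one of the three sides, put
\[
\omega(p)=|p|+\#\{W\in\HH: W\text{ is living and crosses a hyperplane crossed by }p\}.
\]
Apply Lemma~\ref{overlap} to the star containing a living $W$. It shows that $W$ is counted for boundedly many pieces. Hence
\begin{equation}\label{eq:sum}
\sum_p\omega(p)=O(n).
\end{equation}

Let $v$ be a vertex with $\HH(x,v)\subseteq\HH$. Suppose that $v$ is an endpoint of an edge dual to a hyperplane $U$ crossed by $p$. The path $\gamma$ also contains an edge dual to $U$; let $v'$ be its endpoint on the side of $v$. Every hyperplane separating $v$ from $v'$ belongs to $\HH$ and crosses $U$. Only the living ones change the height, so
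\begin{equation}\label{eq:height}
1+|h(v)|=O(\omega(p)).
\end{equation}
Every vertex used below is reached from $x$ by a path crossing only members of $\HH$, so it satisfies $\HH(x,v)\subseteq\HH$.

\emph{Step 2: strands.} A hyperplane meeting the triangle is dual to exactly two of its edges, and these lie on different sides. Draw the triangle as a circle and join these two edges by a chord. If two chords are linked, the triangle visits all four intersections of the corresponding half-spaces, so the hyperplanes cross.

The chords leaving a piece all end outside it. So if two of them are linked, then two leaving consecutive edges of the piece are linked. These edges span a square, and exchanging them lowers the number of linked pairs by one. After finitely many exchanges, no two chords leaving the same piece are linked.

The chords between two given pieces now occupy a subpath of each. These two subpaths cross the same hyperplanes in opposite orders, and they spell inverse words. Each piece lies in an $a$-star for a colour $a$, so by Lemma~\ref{overlap} it splits into boundedly many such subpaths. Decompose the support of each subpath into irreducible join factors, and sort its letters by factor. Do this in opposite orders on the two matched subpaths.

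Every piece $p$ has now been rearranged into boundedly many paths with irreducible support, which we call \emph{strands}. The strands are matched in pairs that cross the same hyperplanes and spell inverse words. For a strand $q$ of $p$, put $\omega(q)=\omega(p)$. Then \eqref{eq:sum} also holds for the sum over all strands.

The rearrangement of $p$ can be carried out in its preferred colour at cost $O(|p|^2)$. We then give each strand its own preferred colour. By Lemma~\ref{bigon} and \eqref{eq:height}, this costs $O(\omega(p)^d)$. The total cost of this step is $O(n^d)$.

\emph{Step 3: cancellation.} Read the loop from $x$, and choose matched strands $q,\bar q$ with no matched pair between them. Any strand $q'$ between them has its partner outside. So all hyperplanes of $q'$ cross all hyperplanes of $q$, and the two supports form a coloured join. Move $q$ past these strands one at a time, and cancel $[q][\bar q]$. Repeat until no strand is left.

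Each vertex of the rectangle spanned by $q$ and $q'$ lies on an edge parallel to an edge of $q$, and on one parallel to an edge of $q'$. By \eqref{eq:height}, we may take $H=O(\min\{\omega(q),\omega(q')\})$ in Lemma~\ref{rectangle}. So this move costs $O(\omega(q)\omega(q')n^{d-2})$. Any two strands are exchanged at most once, and \eqref{eq:sum} bounds the total by $O(n^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
We use the usual dyadic subdivision \cite{GS,CF}. Let $c(n)$ be the largest cost of replacing $[e_1]\cdots[e_k]$ by $\nu(x,y)$, where $e_1\cdots e_k$ is a path from $x$ to $y$ with $k\leq n$ and $|h|\leq R$. Then $c(1)=0$, and Proposition~\ref{triangle} gives $c(2n)\leq2c(n)+O(n^d)$. Since $d\geq2$, we get $c(n)=O(n^d)$. For a loop, $\nu(x,x)$ is trivial. Lemma~\ref{push} completes the proof.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We prove the lower bounds for diagrams whose height may grow linearly, since this is needed for Corollary~\ref{cones}.

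\begin{theorem}\label{lower}
Suppose that $(\Gamma,\chi)$ has \D k, where $k\in\{3,4\}$. There are null-homotopic words $w_n$, each a product of $O(n)$ words from a fixed finite set representing elements of $K$, and a constant $c>0$ with the following property. For all large $n$, every van Kampen diagram for $w_n$ in $X$ that is based at $1$ and has $h\leq n$ at all vertices has area at least $cn^k$.
\end{theorem}

\subsection{The words and their diagrams}

After inverting some generators, we may assume that $\chi\geq0$ on $V$. There are two cases.
\begin{itemize}
\item[(J)] There is a coloured join $(P,Q)$ with disjoint palettes. If $k=4$, we take one that witnesses \D4. Choose $a\in\Pal(P)$ and $b\in\Pal(Q)$.
\item[(B)] We have $k=3$, and there is an irreducible $P$ with colours $a,b$ in different components of $\Pal(P)$.
\end{itemize}
Neither $P$ nor $Q$ is a single living vertex. In case (J) such a vertex would lie in both palettes, and in case (B) it is excluded by (F2).

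If $P$ is a single dead vertex, let $u_P$ be that letter. Otherwise choose a closed walk $s_1,\dots,s_l,s_1$ through all vertices in the complement graph of $P$, and put $u_P=s_1\cdots s_ls_1^{-1}\cdots s_l^{-1}$. Then $u_P$ represents an element of $K$, and the prefixes of $u_P^n$ have non-negative height. The word $u_P^n$ admits no cancellation or commutation, so it crosses distinct and pairwise disjoint hyperplanes. No two consecutive ones have the same living label. Define $u_Q$ in the same way. Let $\ell$ be the larger of $|u_P|$ and $|u_Q|$, with $\ell=|u_P|$ in case (B).

Choose a path $a=c_0,\dots,c_t=b$ in $L$. Let $\mu=\max_V\chi$, and let $M>4\mu$ be a common multiple of the $\chi(c_j)$. Put $g_j=c_j^{M/\chi(c_j)}$. The word $\tau=\prod_{j=1}^t(g_j^{-1}g_{j-1})^n$ represents $g_0^ng_t^{-n}$. Define
\[
w_n=[u_P^n,\ \tau u_Q^n\tau^{-1}]\quad\text{in case (J)},\qquad w_n=[u_P^n,\tau]\quad\text{in case (B)}.
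\]
These words are null-homotopic and have the required form.

Let $D$ be a diagram for $w_n$ with $h\leq n$. We attach a collar to it. Along each boundary subword $u_P^{\pm n}$ attach the rectangular grid for $[u_P^n,g_0^n]$, and along each $u_Q^{\pm n}$ the grid for $[u_Q^n,g_t^n]$. Along each $(g_j^{-1}g_{j-1})^{\pm n}$ attach the planar staircase for the identity $(g_j^{-1}g_{j-1})^n=g_{j-1}^ng_j^{-n}$. Glue neighbouring parts along their sides labelled $g_j^n$. We obtain a disc diagram $D'$ with
\[
\Area(D')=\Area(D)+O(n^2).
\]
Read from a corner $x$ of height $nM$, its boundary word is $[u_P^n,u_Q^n]$ in case (J) and $u_P^nu_P^{-n}$ in case (B).

Consider the dual curves of $D'$, that is, the cores of its corridors and annuli. They are simple, and crossing curves have adjacent labels. Each hyperplane that meets $\partial D'$ does so exactly twice. So the arcs are as follows. Pairwise disjoint arcs $\alpha_1,\alpha_2,\dots$ join corresponding edges of the two sides labelled $u_P^{n}$. In case (J), pairwise disjoint arcs $\beta_1,\beta_2,\dots$ do the same for $u_Q^{n}$. For a vertex $y$, let $\xi(y)$ and $\eta(y)$ be the numbers of arcs $\alpha_i$ and of arcs $\beta_j$ that separate $y$ from $x$.

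A path labelled by a power of a colour cannot cross two consecutive arcs of either family, so it changes each coordinate by at most $1$. A vertex of a grid is joined to the corresponding side of $D'$ by one such path. A vertex of a staircase is joined to a corner by two. Hence no vertex with $2<\xi<n-2$ lies in a staircase, and
\begin{equation}\label{eq:central}
\text{in case (J), every vertex with $2<\xi<n-2$ and $2<\eta<n-2$ lies in $D$.}
\end{equation}

\subsection{Rings}

A \emph{ring} is a closed dual curve with a living label. A ring \emph{surrounds} another if the latter lies in the open disc it bounds. Two rings that enclose a common point either cross, or one surrounds the other.

Each dual curve separating $y$ from $x$ contributes plus or minus the height of its label to $h(y)-h(x)$, and the other curves contribute nothing. The arcs contribute the heights of prefixes of $u_P^n$ and $u_Q^n$, which are non-negative. If $y\in D$, then $h(x)-h(y)\geq n(M-1)\geq4n\mu$. So \emph{every vertex of $D$ is enclosed by at least $4n$ rings}. List the rings enclosing $y\in D$ so that each comes after all rings that surround it. Call the first $3n$ the \emph{outer rings} of $y$.

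\begin{lemma}\label{cross}
An outer ring of a vertex of $D$ that does not enclose all vertices of $D$ crosses at least $n$ rings.
\end{lemma}

\begin{proof}
Since $D$ is connected, such a ring $A$ is dual to an edge of $D$. At least $4n$ rings enclose the endpoint of this edge outside $A$. They also enclose its midpoint, which lies on $A$. So each of them surrounds or crosses $A$, and fewer than $3n$ surround it.
\end{proof}

Call a ring \emph{wide} if it encloses two vertices whose $\xi$-coordinates differ by at least $\ell$. Define \emph{tall} in the same way using $\eta$. A wide ring crosses $\ell$ consecutive arcs $\alpha_i$, so its label lies in $\Pal(P)$. Likewise, the label of a tall ring lies in $\Pal(Q)$. In case (J), therefore, no ring is both wide and tall. A ring surrounding a wide ring is wide, and a ring surrounding a tall ring is tall.

\begin{lemma}\label{component}
Suppose that every vertex of a path $\pi$ in $D'$ is enclosed by a wide ring. Then there is a component $C$ of $\Pal(P)$ such that every vertex of $\pi$ is enclosed by a ring with label in $C$. The same holds for tall rings and $\Pal(Q)$.
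\end{lemma}

\begin{proof}
Let $y$ be a vertex of $\pi$. The outermost wide rings enclosing $y$ cross pairwise, so their labels lie in one component $C(y)$ of $\Pal(P)$. For adjacent vertices $y,y'$ of $\pi$, the two non-empty sets of enclosing wide rings differ by at most one ring. So some wide ring encloses both vertices, and hence some outermost one does. Thus $C(y)=C(y')$.
\end{proof}

Each crossing occupies its own square. To prove Theorem~\ref{lower}, it therefore suffices to find a constant times $n^k$ ordered pairs of crossing rings.

\subsection{Cubic lower bound}

For every multiple $i$ of $\ell$ with $2<i<n-2$, we find a vertex $y_i\in D$ such that no ring encloses two of the $y_i$. The outer rings of these vertices are then all distinct, and each crosses at least $n$ rings by Lemma~\ref{cross}. This proves Theorem~\ref{lower} for $k=3$.

In case (J), the arcs $\alpha_i$ and $\beta_j$ cross in some square. This square has a vertex $z_{ij}$ with coordinates $(i,j)$. Put $y_i=z_{ii}$, which lies in $D$ by \eqref{eq:central}. A ring enclosing two of these vertices would be both wide and tall.

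In case (B), the arc $\alpha_i$ avoids the staircases. So it runs through a column of one grid, then through $D$, and then through a column of the other grid. One side of its corridor contains a path $\pi$ in $D$ between the two grids, on which $\xi=i$. The ends of $\pi$ are joined to $\partial D'$ by paths labelled $g_0^n$ and $g_t^n$. Here the second grid must be taken in the colour $b$: in case (B), the subword $u_P^{-n}$ lies between $\tau$ and $\tau^{-1}$, and the grid attached along it is the one for $[u_P^n,g_t^n]$. So all rings enclosing one end of $\pi$ are labelled $a$, and all rings enclosing the other are labelled $b$. By Lemma~\ref{component}, some vertex $y_i$ of $\pi$ is enclosed by no wide ring. A ring enclosing two of the $y_i$ would be wide.

\subsection{Quartic lower bound}

Now $(P,Q)$ witnesses \D4. Let $i,j$ be multiples of $3\ell$ with $\ell+2<i,j<n-\ell-2$. From $z_{ij}$, follow the side of the corridor of $\beta_j$ until $\xi$ first differs from $i$ by $\ell$. From $z_{ij}$ again, follow the side of the corridor of $\alpha_i$ until $\eta$ first differs from $j$ by $\ell$. Let $\pi$ be the union of these two paths. On $\pi$, each coordinate stays within $\ell$ of its value at $z_{ij}$, so the vertices of $\pi$ lie in $D$. Moreover, $\pi$ crosses arcs with every label in $P\cup Q$.

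A ring enclosing an endpoint of an edge dual to an arc must cross that arc. So if every vertex of $\pi$ were enclosed by a wide ring, the component given by Lemma~\ref{component} would dominate $Q$. Hence some vertex of $\pi$ is enclosed by no wide ring. Similarly, some vertex is enclosed by no tall ring. The number of enclosing wide rings minus the number of enclosing tall rings changes by at most $1$ along an edge. So the two numbers are equal at some vertex $y_{ij}$ of $\pi$.

Suppose that their common value is at least $n$. A wide ring and a tall ring enclosing $y_{ij}$ must cross, as otherwise the outer one would be both wide and tall. We obtain $n^2$ crossing pairs $(A,A')$ with $A$ wide, $A'$ tall, and both enclosing $y_{ij}$.

Suppose instead that the common value is less than $n$. Then at least $n$ outer rings of $y_{ij}$ are neither wide nor tall, and none of them encloses all of $\pi$. Lemma~\ref{cross} gives $n^2$ crossing pairs $(A,A')$ in which $A$ encloses $y_{ij}$ and is neither wide nor tall.

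Two different vertices $y_{ij}$ differ by at least $\ell$ in some coordinate. In a pair of the first kind, $A$ is not tall and $A'$ is not wide. So no pair of either kind arises from two of these vertices. The number of vertices $y_{ij}$ grows quadratically, and Theorem~\ref{lower} follows for $k=4$. \qed

\subsection{Dehn functions and asymptotic cones}

Choose a finite presentation of $K$ whose generators include the finitely many words of Theorem~\ref{lower}.

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{tree} and Theorem~\ref{upper} give everything except the lower bounds for $d\in\{3,4\}$. Fix a diagram in $X$ for each relator of $K$. Substituting these into a minimal diagram for $w_n$ over $K$ gives a diagram in $X$ of bounded height and area $O(\Area_K(w_n))$. By Theorem~\ref{lower}, $\delta_K(n)\succcurlyeq n^d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cones}]
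If \D3 fails, then $\delta_K(n)\preccurlyeq n^2$, and groups with this property have simply connected asymptotic cones \cite{Papasoglu}.

Suppose that \D3 holds and that some cone is simply connected. We may take its scaling factors $n_i\to\infty$ to be integers. The loops $w_{n_i}$ converge to a Lipschitz loop in the cone, which bounds a continuous disc. Fix $\varepsilon>0$. Triangulate the disc finely, and approximate the images of its finitely many vertices in $K$. For infinitely many $i$, this divides $w_{n_i}$ into a bounded number of loops of length at most $\varepsilon n_i$ in the Cayley graph of $K$. Each of them has a filling in $X$ of area $O(n_i^2)$ and height $O(\varepsilon n_i)$. For small $\varepsilon$ and large $i$, this contradicts Theorem~\ref{lower}.
\end{proof}

\section{A polynomial bound in every corank}\label{sec:poly}

A coabelian subgroup has finite index in the kernel $K$ of an epimorphism $\phi\colon A_\Gamma\to\Z^r$. So it suffices to prove Theorem~\ref{poly} for such a kernel. We assume that $K$ is finitely presented.

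\subsection{A larger kernel}

Let $\hat A$ be the right-angled Artin group on generators $v^{(i)}$, for $v\in V$ and $0\leq i\leq r$, in which $v^{(i)}$ and $w^{(j)}$ commute exactly when $v$ and $w$ do. It contains $r+1$ copies of $A_\Gamma$, written $g\mapsto g^{(i)}$. Let $\hat\phi\colon\hat A\to(\Z^r)^{r+1}$ send $v^{(i)}$ to $\phi(v)$ in the $i$th factor, and put $\hat K=\ker\hat\phi$.

\begin{lemma}
The group $\hat K$ is finitely presented.
\end{lemma}

\begin{proof}
A non-zero real character $\hat\chi$ factoring through $\hat\phi$ restricts on the copies of $A_\Gamma$ to characters $\chi_0,\dots,\chi_r$ factoring through $\phi$. Let $\chi$ be a generic linear combination of these. Then $v$ is living for $\chi$ exactly when some $v^{(i)}$ is living for $\hat\chi$. So the living subgraph of $\hat\chi$ arises from that of $\chi$ by replacing each vertex with a non-empty clique. In the same way, the palette of a vertex or edge for $\hat\chi$ arises from the palette of its image in $\Gamma$. This operation preserves the homotopy type of the flag complex. Now apply Theorem~\ref{mmv} to $\phi$ and then to $\hat\phi$.
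\end{proof}

For $x\in\Z^r$, define homomorphisms $f_x\colon\hat A\to A_\Gamma$ and $\theta_x,\sigma_x\colon\hat A\to\hat A$ as follows. Put $f_x(v^{(0)})=v$ and $\theta_x(v^{(0)})=\sigma_x(v^{(0)})=v^{(0)}$. For $i\geq1$, put
\[
f_x(v^{(i)})=v^{x_i},\qquad \theta_x(v^{(i)})=v^{(i)}(v^{(0)})^{x_i},\qquad \sigma_x(v^{(i)})=(v^{(i)})^2(v^{(0)})^{x_i}.
\]
These maps induce linear maps of the abelian quotients. So $f_x(\hat K)\subseteq K$, and $\theta_x,\sigma_x$ preserve $\hat K$. Checking on generators gives
\begin{equation}\label{eq:monoid}
f_x\theta_y=f_{x+y},\quad f_x\sigma_y=f_{2x+y},\quad \theta_x\theta_y=\theta_{x+y},\quad \sigma_x\theta_y=\sigma_{x+y},\quad \theta_x\sigma_y=\sigma_{2x+y}.
\end{equation}

\subsection{Binary expansions}

Fix finite presentations of $K$ and $\hat K$ with generating sets $S$ and $\hat S$. Choose an integer $b\geq1$ such that $B=\{-b,\dots,b\}^r$ contains $\phi(V)$. For $y\in B$, lift $\theta_y$ and $\sigma_y$ to endomorphisms $\Theta_y$ and $\Sigma_y$ of the free group $F(\hat S)$.

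Put $I_k=\{-2^k,\dots,2^k-1\}^r$. For $x\in I_0$, choose a lift $\Phi_x\colon F(\hat S)\to F(S)$ of $f_x$. For any other $x$, write $x=2x'+\epsilon$ with $\epsilon\in\{0,1\}^r$, and define $\Phi_x=\Phi_{x'}\Sigma_\epsilon$. If $x\in I_k$, then $x'\in I_{k-1}$, so this recursion defines a lift of every $f_x$.

\begin{lemma}\label{binary}
There is a polynomial $\wp$ such that, for all $x\in\Z^r$:
\begin{enumerate}
\item $\Area_K(\Phi_x(w))\leq\wp(|x|)\Area_{\hat K}(w)$ for every null-homotopic word $w$ in $\hat S$;
\item $\Area_K\big(\Phi_{x+y}(s)\,\Phi_x\Theta_y(s)^{-1}\big)\leq\wp(|x|)$ for all $y\in B$ and $s\in\hat S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x\in I_k$ for some $k=O(\log(|x|+2))$, it suffices to give bounds exponential in $k$. Each of the finitely many chosen lifts multiplies lengths and areas by at most a constant $C$. So $\Phi_x$ multiplies areas by at most $C^{k+1}$, which proves (1).

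Let $E_k$ be the largest area in (2) for $x\in I_k$. Apart from finitely many pairs $(x,y)$, neither $x$ nor $x+y$ lies in $I_0$. In that case write $x=2x'+\epsilon$ and $\epsilon+y=2y'+\epsilon'$, with $\epsilon,\epsilon'\in\{0,1\}^r$. Then $y'\in B$, and
\[
\Phi_{x+y}(s)=\Phi_{x'+y'}\Sigma_{\epsilon'}(s),\qquad \Phi_x\Theta_y(s)=\Phi_{x'}\Sigma_\epsilon\Theta_y(s).
\]
Treating the letters of $\Sigma_{\epsilon'}(s)$ one at a time, we turn the first word into $\Phi_{x'}\Theta_{y'}\Sigma_{\epsilon'}(s)$ with area at most $CE_{k-1}$. By \eqref{eq:monoid}, the words $\Theta_{y'}\Sigma_{\epsilon'}(s)$ and $\Sigma_\epsilon\Theta_y(s)$ are equal in $\hat K$. There are finitely many such identities, so their images under $\Phi_{x'}$ have area $O(C^k)$. Thus $E_k\leq CE_{k-1}+O(C^k)$, and $E_k$ grows at most exponentially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Choose $t_1,\dots,t_r\in A_\Gamma$ mapping to the standard basis of $\Z^r$, and put $t=t_1^{(1)}\cdots t_r^{(r)}$. For $v\in V$, the element $t\,v^{(0)}\,\theta_{\phi(v)}(t)^{-1}$ lies in $\hat K$. Represent it by a word $\kappa_v$ in $\hat S$.

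Label the edge of $X$ from $g$ to $gv$ by the word $\Phi_{\phi(g)}(\kappa_v)$. By \eqref{eq:monoid}, the label of a path from $g$ to $g'$ represents $f_{\phi(g)}(t)\,g^{-1}g'\,f_{\phi(g')}(t)^{-1}$. Since $f_0(t)=1$, this equals $g^{-1}g'$ when $g,g'\in K$.

Consider a square based at $g$ with sides $u,v\in V$, and put $x=\phi(g)$. Its boundary label is
\[
\Phi_x(\kappa_u)\,\Phi_{x+\phi(u)}(\kappa_v)\,\Phi_{x+\phi(v)}(\kappa_u)^{-1}\,\Phi_x(\kappa_v)^{-1}.
\]
By Lemma~\ref{binary}(2), with area $O(\wp(|x|))$ this becomes the image under $\Phi_x$ of the fixed word
\[
\kappa_u\,\Theta_{\phi(u)}(\kappa_v)\,\Theta_{\phi(v)}(\kappa_u)^{-1}\,\kappa_v^{-1}.
\]
This word represents $t[u^{(0)},v^{(0)}]t^{-1}=1$. By Lemma~\ref{binary}(1), the label of the square has area $O(\wp(|x|))$ in $K$.

Let $w$ be a null-homotopic word of length $n$ in $S$. Spell each generator by a fixed word in $V^{\pm1}$. The resulting loop in $X$ bounds $O(n^2)$ squares, all within distance $O(n)$ of the identity. So its label has polynomially bounded area. That label is obtained from $w$ by replacing each generator with a fixed word representing the same element. Undoing these replacements adds area $O(n)$.
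\end{proof}

\section{Non-integer exponents}\label{sec:dense}

\subsection{The groups}

\begin{definition}
Let $\alpha>2$. Linear forms $\lambda_1,\dots,\lambda_m$ on $\R^r$ are \emph{$\alpha$-balanced} if their kernels are spanned by vectors of $\Z^r$ and, for every $i$:
\begin{itemize}
\item[(B1)] $|\lambda_i(x)|^\alpha\leq\sum_{j\neq i}|\lambda_j(x)|^\alpha$ for all $x\in\R^r$;
\item[(B2)] there is $\xi_i\in\R^r$ with $\lambda_i(\xi_i)=1$ such that the numbers $\rho_{ij}=|\lambda_j(\xi_i)|$, for $j\neq i$, are less than $1$ and satisfy $\sum_{j\neq i}\rho_{ij}^\alpha=1$.
\end{itemize}
\end{definition}

Fix such forms, with indices taken modulo $m$. Let $T_i$ be a copy of $\Z^r$, with elements $t_i(x)$. Let $U_i$ be a copy of $\Z^r\cap\ker\lambda_i$, with elements $u_i(x)$. Let $G$ be the quotient of the free product of all these groups by the relations
\[
[U_i,T_{i-1}]=[U_i,T_i]=1.
\]
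After choosing bases, $G$ is a right-angled Artin group. Define $\psi\colon G\to\Z^r$ by $\psi(t_i(x))=\psi(u_i(x))=x$, and put $N=\ker\psi$. Let $\pi\colon\Z^r*\langle z\rangle\to\Z^r$ be the retraction killing $z$. Put
\[
A=G\times(\Z^r*\langle z\rangle),\qquad K=\{(g,g')\in A:\psi(g)=\pi(g')\}.
\]
Then $K$ is the kernel of an epimorphism $A\to\Z^r$. The group $A$ is right-angled Artin. Its graph depends only on $m$ and $r$, and has $m(2r-1)+r+1$ vertices.

\begin{theorem}\label{snow}
The group $K$ is finitely presented, and $\delta_K(n)\asymp n^{\alpha+2}$.
\end{theorem}

The projection $K\to G$ has the section $g\mapsto(g,\psi(g))$. Its kernel is free on the elements $xzx^{-1}$ with $x\in\Z^r$, and $G$ permutes these as it permutes $G/N$. Hence
\begin{equation}\label{eq:hnn}
K\cong\langle G,z\mid [z,g]=1\text{ for all }g\in N\rangle.
\end{equation}

\subsection{Upper bound}

Let $S$ be a finite set of words in the generators of $G$ that represent elements of $N$. Let $\mathcal P$ be the finite presentation $\langle G,z\mid[z,s],\ s\in S\rangle$. For a word $w$ in the generators of $G$, put $c(w)=\Area_{\mathcal P}([z,w])$, which may be infinite. The function $c$ is subadditive and invariant under inversion and free equivalence. If $w=w'$ in $G$, then
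\begin{equation}\label{eq:change}
c(w)\leq c(w')+2(|w|+|w'|)^2.
\end{equation}

\begin{lemma}\label{snowupper}
For a suitable $S$, every word $w$ representing an element of $N$ satisfies $c(w)=O(|w|^{\alpha+1})$. Consequently $S$ generates $N$, and $\mathcal P$ presents $K$.
\end{lemma}

\begin{proof}
Spell $t_i(x)$ by a shortest word, and let $e_i(x)=t_{i-1}(x)t_i(x)^{-1}$. The product $e_1(x)\cdots e_m(x)$ is freely trivial, so
\begin{equation}\label{eq:cycle}
c(e_i(x))\leq\sum_{j\neq i}c(e_j(x)).
\end{equation}
Put into $S$ the words $t_{i-1}(y)u_i(-y)$ and $u_i(y)t_i(-y)$, for $y$ in the basis of $\Z^r\cap\ker\lambda_i$. For every $y\in\Z^r\cap\ker\lambda_i$, we have in $G$
\[
e_i(x+y)=\big(t_{i-1}(y)u_i(-y)\big)\,e_i(x)\,\big(u_i(y)t_i(-y)\big).
\]
Each outer factor depends homomorphically on $y$, so it is a product of $O(|y|)$ members of $S^{\pm1}$. By \eqref{eq:change},
\begin{equation}\label{eq:slide}
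c(e_i(x))\leq c(e_i(x'))+O(|x|^2+|x'|^2)\qquad\text{whenever }\lambda_i(x)=\lambda_i(x').
\end{equation}

Call $x\in\Z^r$ \emph{$i$-central} if $|x-\lambda_i(x)\xi_i|\leq b$. Here $b$ is chosen so large that, for each $i$, every coset of $\Z^r\cap\ker\lambda_i$ contains an $i$-central vector. Let $\rho=\max\rho_{ij}<1$, and let $s_0=b\max_j\|\lambda_j\|/(1-\rho)$. For $s\geq0$, put
\[
f(s)=\max\{c(e_i(x)):1\leq i\leq m,\ x\text{ is $i$-central},\ |\lambda_i(x)|\leq s+s_0\}.
\]
Add to $S$ the finitely many words that occur for $s=1$, so that $f(1)\leq1$.

If $(i,x)$ occurs in the definition of $f(s)$ and $j\neq i$, then
\[
|\lambda_j(x)|\leq\rho_{ij}(s+s_0)+b\|\lambda_j\|\leq\rho_{ij}s+s_0.
\]
Apply \eqref{eq:cycle}, and then use \eqref{eq:slide} to replace $x$ by a $j$-central vector in the $j$th term. This gives a constant $C$ such that
\[
f(s)\leq Cs^2+\max_i\sum_{j:\,\rho_{ij}>0}f(\rho_{ij}s)\qquad(s\geq1).
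\]
Since $\alpha>2$, the number $\kappa=\min_i\sum_{j\neq i}\rho_{ij}^2$ exceeds $1$. The function $g(s)=f(s)+Cs^2/(\kappa-1)$ therefore satisfies the same inequality without the term $Cs^2$. Let $\rho'$ be the least positive $\rho_{ij}$, and choose $C'$ with $g(s)\leq C's^\alpha$ on $[\rho',1]$. By (B2) and induction on $l$, this bound holds on $[\rho',\rho^{-l}]$ for every $l$. Using \eqref{eq:slide} once more, we get $c(e_i(x))=O(|x|^\alpha)$ for all $x$.

Now let $w=v_1\cdots v_n$ represent an element of $N$, and put $x_l=\psi(v_1\cdots v_l)$. Then $w$ is freely equal to the product of the words $t_0(x_{l-1})v_lt_0(x_l)^{-1}$. If $v_l$ lies in $T_i$ or $U_i$, this word is equal in $G$ to
\[
e_1(x_{l-1})\cdots e_i(x_{l-1})\cdot v_l\,t_i(\psi(v_l))^{-1}\cdot\big(e_1(x_l)\cdots e_i(x_l)\big)^{-1}.
\]
In $G$, the middle factor is trivial or equal to a member of $S^{\pm1}$. So each of the $n$ words contributes $O(n^\alpha)$ to $c(w)$.

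By Britton's lemma, $c(w)<\infty$ implies $w\in\langle S\rangle$. Thus $S$ generates $N$, and $\mathcal P$ presents $K$ by \eqref{eq:hnn}.
\end{proof}

\subsection{Lower bound}

Choose $y\in\Z^r$ with $\lambda_1(y)\neq0$. Put $e=t_0(y)t_1(-y)$ and $w_n=t_0(ny)\,e^n\,t_0(-ny)$. The word $w_n$ has length $O(n)$ and represents an element of $N$.

\begin{lemma}\label{snowlower}
The length of $w_n$ with respect to $S$ is at least a positive constant times $n^{\alpha+1}$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\bigoplus_i\Z[G/U_i]$, and let $\epsilon_i\in\mathcal C$ be the coset $U_i$. Put $\eta_i=\epsilon_1+\dots+\epsilon_i$, with $\eta_0=0$, and let $\mathcal M=\mathcal C/\Z G\eta_m$. Give a coset $gU_i$ the \emph{weight} $|\lambda_i(\psi(g))|^\alpha$. This is well defined and invariant under the action of $N$. The weight of an element of $\mathcal C$ is the sum of the weights of the cosets in its support.

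For a generator $g$ in $T_i$ or $U_i$, put $\partial g=(1-g)\eta_i\in\mathcal M$. Since $U_{i+1}$ fixes $\epsilon_{i+1}$ and $\eta_m=\eta_0$ in $\mathcal M$, the same formula holds for generators in $U_{i+1}$. So $\partial$ agrees with an inner derivation on the generators of $\langle U_i,T_i,U_{i+1}\rangle$. Each defining relator involves the generators of just one such subgroup. Hence $\partial$ extends to a derivation $G\to\mathcal M$, with $\partial(gg')=\partial g+g\,\partial g'$.

If $w_n$ has length $l$ with respect to $S$, this rule shows that $\partial w_n$ has a representative $\zeta\in\mathcal C$ of weight $O(l)$. It also gives the representative
\[
\zeta_0=\sum_{k=0}^{n-1}t_0(ny)\,e^k\,(t_0(y)-e)\,\epsilon_1 .
\]
The $2n$ cosets in $\zeta_0$ each have weight at least $|n\lambda_1(y)|^\alpha$. It remains to show that $\zeta$ weighs at least as much as $\zeta_0$.

Form the bipartite graph in which each $g\in G$ is joined to $gU_1,\dots,gU_m$. The subgroup $F$ generated by the $U_i$ is their free product. So this graph is a forest, with one tree for each coset of $F$. The $2n$ group elements in $\zeta_0$ remain distinct in the quotient $T_1*\dots*T_m$ of $G$, in which $F$ dies. Hence the cosets in $\zeta_0$ lie in different trees. We take them as the roots of these trees.

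Write $\zeta-\zeta_0=\sum_g a(g)\,g\eta_m$, with $a\colon G\to\Z$ finitely supported. The coefficient of a coset in this sum is the sum of $a$ over its neighbours. In one of the rooted trees, call a coset \emph{active} if it is the root or if its parent $g$ has $a(g)\neq0$. An active coset outside the support of $\zeta$ has a child $g'$ with $a(g')\neq0$. Indeed, for the root the values of $a$ on its neighbours add up to $\pm1$. For any other coset they add up to $0$, while the value at the parent is non-zero.

Start with the set consisting of the root. Whenever a member is outside the support of $\zeta$, replace it by the $m-1$ children of such a $g'$. These are active, and by (B1) the total weight does not decrease. The process stops, because no $g'$ is used twice and $a$ has finite support. It ends with distinct cosets in the support of $\zeta$, all in the given tree, whose total weight is at least that of the root. Summing over the $2n$ trees finishes the proof.
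\end{proof}

\begin{proof}[Proof of Theorem~\ref{snow}]
Take a null-homotopic word of length $n$ over $\mathcal P$. If it contains $z^{\pm1}$, then by Britton's lemma it has a subword $z^{\pm1}wz^{\mp1}$, where $w$ is a word in the generators of $G$ representing an element of $N$. By Lemma~\ref{snowupper}, deleting these two letters takes area $O(n^{\alpha+1})$. After at most $n$ such steps we have a null-homotopic word in $G$, of area at most $n^2$. So $\delta_K(n)\preccurlyeq n^{\alpha+2}$.

In a diagram over $\mathcal P$ for $[z^n,w_n]$, there are $n$ non-crossing $z$-corridors joining $z^n$ to $z^{-n}$. The side of each spells a word in $S$ that represents $w_n$, with one letter for each $2$-cell. By Lemma~\ref{snowlower}, $\delta_K(n)\succcurlyeq n^{\alpha+2}$.
\end{proof}

\subsection{Balanced families}

\begin{proof}[Proof of Theorem~\ref{dense}]
(1) Put $\alpha=\beta-2$, so that $\alpha>2$ and $(1+p^{1-\alpha})^k=2$. Consider the functions $x\colon\{0,\dots,p\}^k\to\R$ whose sum along every line parallel to an axis is zero. The integer-valued ones form a lattice in this space, of rank $p^k$. For each $i\in\{0,\dots,p\}^k$, let $\lambda_i(x)=x(i)$.

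If $p+1$ real numbers add up to zero, convexity shows that the sum of the $\alpha$th powers of their absolute values is at least $1+p^{1-\alpha}$ times any one term. Applying this in each of the $k$ directions gives
\[
\sum_j|x(j)|^\alpha\geq(1+p^{1-\alpha})^k|x(i)|^\alpha=2|x(i)|^\alpha,
\]
which is (B1). Equality holds for $\xi_i(j)=(-1/p)^{l}$, where $l$ is the number of coordinates in which $i$ and $j$ differ. This gives (B2), so Theorem~\ref{snow} applies.

The sequence $-\log(2^{1/k}-1)$ starts at $0$ and increases to infinity with bounded gaps. Dividing by $\log p$ and letting $p\to\infty$ proves density.

(2) Identify $\Z^2$ with the hexagonal lattice $\Z[e^{\pi\sqrt{-1}/3}]$ in the Euclidean plane. For $0\leq\theta\leq\pi/12$, let $\lambda_1,\dots,\lambda_6$ be forms of norm $1$ whose kernels are the lines at angles $\pm\theta+l\pi/3$, for $l\in\{0,1,2\}$. The symmetries of the lattice permute these forms transitively up to sign. Hence
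\[
\mu(\theta,\alpha)=\min\Big\{\Big(\sum_{j\neq i}|\lambda_j(x)|^\alpha\Big)^{1/\alpha}:\lambda_i(x)=1\Big\}
\]
does not depend on $i$. We have $\sum_j\lambda_j(x)^2=3|x|^2$. It follows that the minimum is attained, that $\mu$ is continuous, and that $\mu(\theta,2)=\sqrt2$.

Let $\theta>0$. The six lines are distinct, so at most one $\lambda_j$ vanishes at any $x\neq0$. Thus $\mu$ is strictly decreasing in $\alpha$. The unit vector with $\lambda_i(x)=1$ shows that $\mu<1$ for large $\alpha$. So there is a unique $\alpha(\theta)>2$ with $\mu(\theta,\alpha(\theta))=1$, and it depends continuously on $\theta$. For this exponent (B1) holds. A minimiser $\xi_i$ satisfies (B2), because at least four of the $\rho_{ij}$ are positive. For a dense set of $\theta$, all six lines are spanned by lattice vectors, and the forms are then $\alpha(\theta)$-balanced.

At $\theta=0$, one of the other forms equals $\pm\lambda_i$, and the remaining four have no common non-zero root. So $\mu(0,\alpha)>1$ for all $\alpha$, and $\alpha(\theta)\to\infty$ as $\theta\to0$. At $\theta=\pi/12$, the unit vector gives
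\[
\mu(\pi/12,6)^6\leq2(\sqrt3/2)^6+2(1/2)^6=7/8,
\]
so $\alpha(\pi/12)<6$. The exponents $\alpha(\theta)+2$ given by Theorem~\ref{snow} therefore include a dense subset of $[8,\infty)$. Since $m=6$ and $r=2$ throughout, they all arise from one graph with $21$ vertices.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDDY} A.~Abrams, N.~Brady, P.~Dani, M.~Duchin and R.~Young, \emph{Pushing fillings in right-angled Artin groups}, J. Lond. Math. Soc. 87 (2013).

\bibitem{ABILM1} D.~Ascari, F.~Bertolotti, G.~Italiano, C.~Llosa Isenrich and M.~Migliorini, \emph{Dehn functions of subgroups of products of free groups. Part I: Uniform upper bounds}, arXiv:2406.19860.

\bibitem{ABILM2} D.~Ascari, F.~Bertolotti, G.~Italiano, C.~Llosa Isenrich and M.~Migliorini, \emph{Dehn functions of subgroups of products of free groups. Part II: Precise computations}, arXiv:2502.03180.

\bibitem{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

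\bibitem{BrBr} N.~Brady and M.~R.~Bridson, \emph{There is only one gap in the isoperimetric spectrum}, Geom. Funct. Anal. 10 (2000).

\bibitem{BBFS} N.~Brady, M.~R.~Bridson, M.~Forester and K.~Shankar, \emph{Snowflake groups, Perron--Frobenius eigenvalues and isoperimetric spectra}, Geom. Topol. 13 (2009).

\bibitem{BF} N.~Brady and M.~Forester, \emph{Snowflake geometry in CAT(0) groups}, J. Topol. 10 (2017).

\bibitem{BS} N.~Brady and I.~Soroko, \emph{Dehn functions of subgroups of right-angled Artin groups}, Geom. Dedicata 200 (2019).

\bibitem{Bridson} M.~R.~Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. 20 (2013).

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BG} K.-U.~Bux and C.~Gonzalez, \emph{The Bestvina--Brady construction revisited: geometric computation of $\Sigma$-invariants for right-angled Artin groups}, J. London Math. Soc. 60 (1999).

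\bibitem{CF} W.~Carter and M.~Forester, \emph{The Dehn functions of Stallings--Bieri groups}, Math. Ann. 368 (2017).

\bibitem{CGM} Y.-C.~Chang, J.~Garc\'ia-Mej\'ia and M.~Migliorini, \emph{Complete classification of the Dehn functions of Bestvina--Brady groups}, Geom. Funct. Anal. 36 (2026); arXiv:2507.07566.

\bibitem{Dison} W.~Dison, \emph{An isoperimetric function for Bestvina--Brady groups}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem{GS} S.~Gersten and H.~Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002).

\bibitem{KL} R.~Kropholler and C.~Llosa Isenrich, \emph{Dehn functions of coabelian subgroups of direct products of groups}, arXiv:2103.05093.

\bibitem{LI} C.~Llosa Isenrich, \emph{From the second BNSR invariant to Dehn functions of coabelian subgroups}, arXiv:2404.12334.

\bibitem{LW} C.~Llosa Isenrich and J.~Weis, \emph{A Brown theorem for Dehn functions of graphs of groups}, arXiv:2608.07191.

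\bibitem{MMV} J.~Meier, H.~Meinert and L.~VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998).

\bibitem{Papasoglu} P.~Papasoglu, \emph{On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality}, J. Differential Geom. 44 (1996).

\bibitem{SW} R.~Sauer and J.~Weis, \emph{Polynomial homological Dehn functions from non-proper actions}, arXiv:2606.25897.

\bibitem{Wise} D.~T.~Wise, \emph{From riches to raags: 3-manifolds, right-angled Artin groups, and cubical geometry}, CBMS Regional Conference Series in Mathematics 117, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
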